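# The exact extent of the never continuously random reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{NCR}_n$ be the set of reals that are not $n$-random for any continuous measure. Reimann and Slaman proved that each $\mathrm{NCR}_n$ is countable, and that proving this for all $n$ requires infinitely many iterations of the power set. We obtain the exact result at every level. The Turing downward closure of $\mathrm{NCR}_n$ is the set of reals of $L_{\gamma_n}$, where $L_{\gamma_n}$ is the least level of $L$ over which all $\Sigma^0_n$ games have definable winning strategies. Set theory with $k$ iterated power sets of $\omega$ proves that $\mathrm{NCR}_n$ is countable if and only if $n\le k+3$. In particular, second-order arithmetic proves this for $n=3$ but not for $n=4$.

## 1. Introduction

A real $X\in2^\omega$ is *$n$-random for* a probability measure $\mu$ if, for some representation $Z$ of $\mu$, it passes every Martin-Löf $\mu$-test that is c.e. in $Z^{(n-1)}$. The set $\mathrm{NCR}_n$ consists of the reals that are $n$-random for no continuous (that is, atomless) measure. It is $\Pi^1_1$, and $\mathrm{NCR}_n\subseteq\mathrm{NCR}_{n+1}$.

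All pointclasses are lightface. A *$\Sigma^0_n$ game* is a game on $\omega$ in which one player's winning set is $\Sigma^0_n$. The theory $\mathsf{ZFC}^-_k$ is ZFC without Power Set, together with "$\mathcal P^k(\omega)$ exists".

### Previous results

Reimann and Slaman [RS15] showed that every member of $\mathrm{NCR}_1$ is hyperarithmetic. By an observation of Kjos-Hanssen and Montalbán (see [RS15]), $\mathrm{NCR}_1$ is Turing cofinal in the hyperarithmetic reals. Further results on its degrees appear in [BGMS, LR] and in Porter [P], who asks how close to effective a measure witnessing continuous randomness can be.

For general $n$, the best results I know are the two main theorems of [RS22].

* $\mathrm{NCR}_n$ is countable. It is contained in a countable model of $\mathsf{ZFC}^-_{n+3}$.
* For some computable function $G$, the theory $\mathsf{ZFC}^-_k$ does not prove that $\mathrm{NCR}_{G(k)}$ is countable.

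These bounds do not locate $\mathrm{NCR}_n$ for any $n\geq2$.

### New results

Define the following ordinals.

* $\gamma_1=\omega_1^{CK}$.
* $\gamma_2$ is the supremum of the ranks of the well-founded trees on $\omega$ that belong to the pointclass $\Game\Sigma^0_2$.
* $\gamma_3$ is the least $\beta$ that has an *infinite $\Sigma_2$-nesting*. This means that some ill-founded model $N$ of KP with standard ordinal part $\beta$ has standard ordinals $\zeta_0\le\zeta_1\le\cdots$ and nonstandard ordinals $s_0>s_1>\cdots$ such that $N\models L_{\zeta_i}\prec_{\Sigma_2}L_{s_i}$ for all $i$.
* $\gamma_{k+4}$ is the least limit ordinal $\theta$ such that $L_\theta\models$ "$\omega_{k+1}$ exists, and every tree on $\omega_{k+1}$ has an infinite branch or a rank function".

These ordinals come from the study of determinacy: $\gamma_n$ is the least $\gamma$ such that every $\Sigma^0_n$ game has a winning strategy in $L_{\gamma+1}$ (see §8). We use the following theorem without proof.

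**Theorem 1.1** (Welch [W11, W15] for $n=3$; Hachtman [H] for $n\ge4$). *For $n\ge3$, every $\Sigma^0_n$ game has a winning strategy in $L_{\gamma_n+1}$. The ordinal $\gamma_3$ is a limit of admissible ordinals and lies below the least level of $L$ satisfying $\mathsf{ZFC}^-$.*

Our results are as follows.

**Theorem A.** *For every $n\ge1$, $\mathrm{NCR}_n\subseteq L_{\gamma_n}$, and every real in $L_{\gamma_n}$ is Turing reducible to a member of $\mathrm{NCR}_n$.*

The case $n=1$ is the known result above. The cases $n\geq 2$ are new.

**Theorem B.**

1. *$\mathsf{ZFC}^-_k$ proves that $\mathrm{NCR}_n$ is countable if and only if $n\le k+3$. Second-order arithmetic proves it if and only if $n\le3$.*
2. *Let $n\ge3$ and let $\alpha$ be a limit of admissible ordinals. Then $L_\alpha$ satisfies "$\mathrm{NCR}_n$ is countable" if and only if it satisfies $\Sigma^0_n$ determinacy.*

**Theorem C.** *For each $n\geq1$ there is a $\Sigma^0_n$ game such that every winning strategy $\tau$ has the following property. Every real $X\not\le_T\tau$ is $n$-random for a continuous measure computable from $X\oplus\tau$.*

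There are two new ingredients. The first is a variant of Davis's perfect set game (§2), which replaces both the cone argument and the Kumabe–Slaman forcing of [RS22]. The second is a Fubini argument (§3), which turns a definable way of comparing reals into a randomness test without adding a quantifier.

The comparisons of models in §§5–6 adapt methods that H. Friedman, Martin, Hachtman and Welch developed for lower bounds on determinacy. We prove the versions that we need.

## 2. Upper bounds: two games

A *tree map* is a function $T:2^{<\omega}\to2^{<\omega}$ such that $T(\varnothing)=\varnothing$ and, for all $\rho$, the strings $T(\rho0)$ and $T(\rho1)$ are incomparable extensions of $T(\rho)$. Put $T(R)=\bigcup_kT(R{\restriction}k)$.

The image $\mu_T$ of Lebesgue measure under $R\mapsto T(R)$ is continuous and computable from $T$. If $R$ is Martin-Löf random relative to $T^{(n-1)}$, then $T(R)$ is $n$-random for $\mu_T$, because tests pull back along $T$.

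Let $P$ be the set of pairs $(T,R)$ such that $R$ lies outside the first component, of measure at most $1/2$, of the universal Martin-Löf test relative to $T^{(n-1)}$. Then:

* $P$ is $\Pi^0_n$;
* for every $T$ there is an $R$ with $(T,R)\in P$;
* if $(T,R)\in P$, then $T(R)\notin\mathrm{NCR}_n$.

**The game $G_n$.** The players are Builder and Challenger. Before round $k$, Builder has played bits $\rho=r_0\cdots r_{k-1}$ and a tree map $T$ on $2^{\le k}$. The round has three moves.

1. Builder plays a bit $r_k$.
2. Challenger plays two incomparable extensions of $T(\rho)$.
3. Builder extends $T$ to $2^{\le k+1}$ so that $T(\rho r_k)$ is one of these two strings.

Builder wins if $(T,R)\in P$, where $R=r_0r_1\cdots$. Legal moves always exist, and we code them so that every natural number is a legal move. Builder's winning set is $\Pi^0_n$.

**Lemma 2.1.** *Challenger has no winning strategy in $G_n$.*

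*Proof.* First, if $a,b$ are incomparable strings and $c,d$ are incomparable strings, then one of $a,b$ is incomparable with one of $c,d$. Otherwise $a$ and $b$ would both be initial segments of the longest common initial segment of $c$ and $d$, and hence comparable.

Fix a strategy $\chi$ for Challenger. We build a tree map $T$ and positions $p_\rho$ consistent with $\chi$. In $p_\rho$, exactly $|\rho|$ rounds have been completed, and Builder has played $\rho$ and $T{\restriction}2^{\le|\rho|}$.

Suppose this has been done for all $\rho\in2^k$. For $i=0,1$, the strategy $\chi$ answers the move $i$ at $p_\rho$ with a pair of incomparable extensions of $T(\rho)$. Choose $T(\rho0)$ from the first pair and $T(\rho1)$ from the second so that they are incomparable. This defines $T{\restriction}2^{\le k+1}$. That single finite map is a legal third move in each of the $2^{k+1}$ positions under consideration. Playing it gives the positions $p_{\rho i}$.

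Now choose $R$ with $(T,R)\in P$. The play $\bigcup_kp_{R\restriction k}$ follows $\chi$ and is won by Builder. ∎

**Lemma 2.2.** *Let $\tau$ be a winning strategy for Builder in $G_n$, and let $X$ be a real. Then one of the following holds.*

1. *$X=T(R)$ for some $(T,R)\in P$ computable from $X\oplus\tau$.*
2. *There is a position consistent with $\tau$ at which Challenger is to move, such that $X$ is computable from the function giving $\tau$'s replies to his possible moves there.*

*Proof.* Challenger tries to maintain $T(\rho)\prec X$. In each round he searches for a pair from which $\tau$ selects an initial segment of $X$. If the search always succeeds, then (1) holds.

Suppose it fails at some position. Let $O$ be the union of the cylinders of all strings that $\tau$ selects in reply to some pair there. Then $X\in[T(\rho)]\setminus O$. This set has at most one element, since two distinct elements would have incomparable initial segments extending $T(\rho)$, and $\tau$ would select one of them. So $\{X\}$ is a $\Pi^0_1$ class relative to the reply function, and (2) follows. ∎

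**Proof of Theorem C.** By Lemma 2.1, a winning strategy in $G_n$ must be Builder's. Apply Lemma 2.2. ∎

For $n\ge3$, Theorems C and 1.1 give $\mathrm{NCR}_n\subseteq L_{\gamma_n+1}$. A second game removes the last level.

By Kleene's theorem on hyperarithmetic quantification, the relation "$Y$ computes every real hyperarithmetic in $X$" is $\Sigma^1_1$. So there is a computable tree $U$ on $2\times\omega$ with the following property: for every $X$ there is an $f$ with $(X,f)\in[U]$, and every such $f$ computes all reals hyperarithmetic in $X$.

**The game $G_n^*$.** Round $k$ again begins with Builder playing $r_k$. Set $y=T(\rho)$ and $u=\varnothing$. Then the following step is repeated. Challenger appends one bit to $y$, and Builder does one of two things.

* She *stops*, ending the round by extending $T$ to $2^{\le k+1}$ with $T(\rho r_k)=y$.
* She *continues*, appending a number to $u$ so that $(y{\restriction}|u|,u)\in U$.

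Builder wins if some round never ends, or if all rounds end and $(T,R)\in P$. Her winning set is the union of a $\Sigma^0_2$ set and a $\Pi^0_n$ set, so it is $\Pi^0_n$ when $n\ge3$.

**Lemma 2.3.** *Challenger has no winning strategy in $G_n^*$. If $\tau$ is a winning strategy for Builder and $\tau$ is hyperarithmetic in $X$, then $X\notin\mathrm{NCR}_n$.*

*Proof.* Suppose $\chi$ is winning for Challenger. Consider a position consistent with $\chi$ at which Builder has just played $r_k$. Let $Y$ be the set of strings $y$ at which she can stop in this round against $\chi$.

Suppose all members of $Y$ are initial segments of one real $X$. Then Builder can continue forever by playing an $f$ with $(X,f)\in[U]$, and she wins. Hence $Y$ contains two incomparable strings. The construction of Lemma 2.1, using these pairs, now defeats $\chi$.

For the second claim, let Challenger play the bits of $X$ against $\tau$. An infinite round would produce $f\le_T\tau\oplus X$ with $(X,f)\in[U]$. But $(\tau\oplus X)'$ is hyperarithmetic in $X$, so $f$ would compute it, which is impossible. Thus every round ends, and $X=T(R)$ with $(T,R)\in P$. ∎

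**Proposition 2.4.** *For $n\ge3$, $\mathrm{NCR}_n\subseteq L_{\gamma_n}$.*

*Proof.* Every perfect set carries a continuous measure, so the $\Pi^1_1$ set $\mathrm{NCR}_n$ has no perfect subset. By the Guaspari–Kechris–Sacks theorem [K], each member $X$ of such a set lies in $L_{\omega_1^X}$.

By Theorem 1.1, Builder has a winning strategy $\tau\in L_{\gamma_n+1}$ for $G_n^*$. If $\omega_1^X>\gamma_n$, then $\tau\in L_{\omega_1^X}$, so $\tau$ is hyperarithmetic in $X$. This contradicts Lemma 2.3. Hence $\omega_1^X\le\gamma_n$. ∎

## 3. A tournament lemma

Let $Z$ represent $\mu$. We use two standard facts, due to Kurtz and Kautz for Lebesgue measure. See [RS22, §2.3] for general measures.

* If $S$ is a $\Sigma^0_n$ relation, then $\mu\{Y':S(Y,Y')\}>q$ is a $\Sigma^0_n(Z)$ condition on the real $Y$ and the rational $q$.
* If the sets $V_m$ are uniformly $\Sigma^0_n(Z)$ and $\mu(V_m)\le2^{-m}$, then $\bigcap_mV_m$ is covered by a $\mu$-test that is c.e. in $Z^{(n-1)}$.

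**Lemma 3.1.** *Let $n\ge2$. Let $C\subseteq2^\omega$ be $\Pi^0_{n-1}$, and let $W$ be a binary relation that is $\Sigma^0_n$ or $\Pi^0_n$. Suppose $X\in C$ and*
$$W(X,Y)\wedge\neg W(Y,X)\quad\text{for all but countably many }Y\in C.$$
*Then $X\in\mathrm{NCR}_n$.*

*Proof.* If $W$ is $\Pi^0_n$, replace $W(Y,Y')$ by $\neg W(Y',Y)$. So we may assume $W=\bigcup_jW_j$ with the $W_j$ uniformly $\Pi^0_{n-1}$. Define
$$Y\rhd Y'\iff\exists j\,\big[W_j(Y,Y')\wedge\forall i\le j\ \neg W_i(Y',Y)\big].$$
This relation is $\Sigma^0_n$ and never holds in both directions. Also, $X\rhd Y$ for all but countably many $Y\in C$.

Let $\mu$ be continuous, with representation $Z$. For rational $\varepsilon>0$ put
$$V_\varepsilon=\big\{Y\in C:\ \mu\{Y':Y'\notin C\text{ or }Y\rhd Y'\}>1-\varepsilon\big\}.$$
These sets are uniformly $\Sigma^0_n(Z)$. They all contain $X$, because countable sets are $\mu$-null.

Let $v=\mu(V_\varepsilon)$ and $E=\{(Y,Y')\in V_\varepsilon^2:\neg(Y\rhd Y')\}$. By Fubini's theorem, $E$ has measure at most $\varepsilon v$. The square $V_\varepsilon^2$ is the union of $E$ and its reflection in the diagonal. So $v^2\le2\varepsilon v$, and $v\le2\varepsilon$. Hence $X$ fails a $\mu$-test that is c.e. in $Z^{(n-1)}$. ∎

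## 4. Models

Besides condensation, we use these standard facts about $L$ (see [B, J]). A tree is a set of finite sequences of ordinals closed under initial segments, and "branch" means infinite branch.

**(L1)** Suppose $d$ is a limit ordinal and $\nu$ is an uncountable successor cardinal of $L_d$. Then $\nu$ is regular in $L_d$, and $L_\nu\models\mathsf{ZFC}^-$. Every set in $L_d$ that is a subset of an element of $L_\nu$ belongs to $L_\nu$.

**(L2)** Let $\beta$ be admissible and let $S\in L_\beta$ be a tree. If $S$ is well-founded, it has a rank function in $L_\beta$. Otherwise it has a branch definable over $L_\beta$. In particular, a level satisfying $\mathsf{ZFC}^-$ contains a branch through each of its ill-founded trees.

Call a limit ordinal $x>\kappa$ *$\kappa$-minimal* if every element of $L_x$ is definable in $L_x$ from ordinals $\le\kappa$. For example, $\kappa+\omega$ is $\kappa$-minimal.

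**Lemma 4.1.** *Let $\beta$ be admissible and let $\kappa$ be an infinite cardinal of $L_\beta$. Let $\kappa^*$ be the next cardinal of $L_\beta$, or $\beta$ if there is none. The $\kappa$-minimal ordinals below $\beta$ form an unbounded subset of $\kappa^*$ of order type $\kappa^*$.*

*Proof.* Each of them has size $\kappa$ in $L_\beta$, and so is below $\kappa^*$. Suppose their supremum $\xi$ is below $\kappa^*$. Let $d<\beta$ be the least limit ordinal above $\xi$ such that $L_d$ contains a surjection $\kappa\to\xi$.

The ordinal $\xi$ is definable from $\kappa$ in $L_d$. So the Skolem hull of $\kappa+1$ in $L_d$ includes $\xi+1$. By the minimality of $d$, the hull collapses to $L_d$. Thus $d$ is $\kappa$-minimal, a contradiction.

The order type is $\kappa^*$ because the set is unbounded and $\Delta_1$ over the admissible set $L_{\kappa^*}$. ∎

Call $L_\alpha$ *good* if $\alpha>\omega$ is admissible, $L_\alpha$ is pointwise definable, and $L_\alpha\models$ "every set is countable".

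**Lemma 4.2.** *If $\alpha_0$ is a limit of admissible ordinals, then every real $A\in L_{\alpha_0}$ is computable from the theory of some good $L_\alpha$ with $\alpha<\alpha_0$.*

*Proof.* By (L1) and Lemma 4.1, $A\in L_x$ for some $\omega$-minimal $x<\alpha_0$. Let $\alpha$ be the next admissible ordinal above $x$. Let $\lambda\le x$ be the supremum of the admissible ordinals below $\alpha$, counting $\omega$.

Then $\lambda$ is definable and countable in $L_\alpha$. So the definable hull of $L_\alpha$ includes $\lambda+1$, and it collapses to an admissible level above $\lambda$. That level must be $L_\alpha$, so $L_\alpha$ is pointwise definable. If $\omega_1$ existed in $L_\alpha$, it would be an admissible ordinal above $\lambda$ by (L1), which is impossible. So $L_\alpha$ is good, and its theory computes all of its reals. ∎

The next lemma is needed only for $n=3$. It is a form of the uniform $\Sigma_2$ Skolem function lemma of S. Friedman and Welch.

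For a limit ordinal $c>\omega$, say that a formula $\varphi$ *settles on* $x$ in $L_c$ if, for all sufficiently large $d<c$, $x$ is the unique element satisfying $\varphi$ in $L_d$. This is a $\Sigma_2$ condition on $x$, uniformly in $c$. It has at most one solution.

**Lemma 4.3.** *Suppose $c>\omega$ is a limit ordinal and $L_c\models$ "every set is countable". Let $H$ be the set of elements on which some formula settles in $L_c$. Then $H=L_\zeta$ for some $\zeta\le c$, and $L_\zeta\prec_{\Sigma_2}L_c$.*

*Proof.* The set $H$ is closed under pairing and projections. Let $p\in H$, and let $\psi(w,p)$ be a $\Pi_1$ formula with a solution in $L_c$. We find a solution in $H$.

Let $h$ be the canonical $\Sigma_1$ Skolem function of $L_c$. By countability, every element of $L_\xi$ is $\Sigma_1$-definable from $\xi$. So there is a least $\xi$ such that some solution has the form $w=h(i,\langle\xi,p\rangle)$. Fix such an $i$.

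If $\xi>0$, let $K$ be the $\Sigma_1$ hull of $\xi\cup\{p\}$. By countability, $K$ is transitive, and each of its elements has the form $h(j,\langle\xi',p\rangle)$ with $\xi'<\xi$. So $K$ contains no solution, and $K=L_{c'}\prec_{\Sigma_1}L_c$ for some $c'<c$. Whenever $\xi'<\xi$ and $h(i,\langle\xi',p\rangle)$ is defined, the failure of $\psi$ at this value is therefore witnessed in $L_{c'}$.

It follows that for all large $d<c$, the ordinal $\xi$ is least such that
$$L_d\models\text{“}h(i,\langle\xi,p\rangle)\text{ is defined and satisfies }\psi(\cdot,p)\text{”}.$$
This also holds if $\xi=0$. Since some formula settles on $p$, some formula settles on $w$.

By the Tarski–Vaught test, $H\prec_{\Sigma_2}L_c$. By countability $H$ is transitive, so it is a level of $L$. ∎

Let $\mathsf T$ be KP with Infinity and full Foundation, together with $V=L$ and the statement of Lemma 4.3. Every good level satisfies $\mathsf T$.

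Let $\mathcal C$ be the set of complete consistent extensions of $\mathsf T$ whose pointwise definable model is an $\omega$-model. This is a $\Pi^0_2$ set of reals. We identify a member of $\mathcal C$ with its pointwise definable model, whose elementary diagram it uniformly computes.

The *standard part* of $N\in\mathcal C$ is the order type $\beta$ of its well-founded ordinals. By the truncation lemma [B], $\beta$ is admissible, and $N$ end-extends $L_\beta$. If $N$ is ill-founded, it has no least nonstandard ordinal. This gives *overspill*: a definable property that holds of all standard ordinals also holds of some nonstandard ordinal.

## 5. The lower bound for $n\ge4$

**Proposition 5.1.** *If $L_\alpha$ is good and $\alpha<\gamma_{k+4}$, then its theory belongs to $\mathrm{NCR}_{k+4}$.*

We construct a $\Pi^0_{k+4}$ relation that identifies the well-founded member of a pair of models. The matching of models one cardinal at a time goes back to Friedman [F] and Martin [Ma]. The use of unranked trees, and of a finite sequence of associated levels, is adapted from Hachtman [H].

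### Matching ordinals

Let $M,N\in\mathcal C$, and let $e$ be a relation between their ordinals. Let $A$ be a level of $M$ containing $\kappa$, and let $B$ be a level of $N$ containing $\lambda$. Write $(A,\kappa)\equiv_e(B,\lambda)$ if
$$A\models\varphi(\bar a,\kappa)\iff B\models\varphi(\bar b,\lambda)$$
for all formulas $\varphi$ and all tuples $\bar a\in A$ and $\bar b\in B$ that are related coordinatewise by $e$.

A *$j$-tuple* consists of ordinals $\kappa_1,\dots,\kappa_j$ of $M$ and $\lambda_1,\dots,\lambda_j$ of $N$. Put $\kappa_0=\lambda_0=\omega$, and let $e_0$ match the natural numbers of the two models. For $i\le j$, let $e_{i+1}(\xi,\eta)$ hold if

* the $\xi$-th $\kappa_i$-minimal ordinal $x$ of $M$ exists,
* the $\eta$-th $\lambda_i$-minimal ordinal $y$ of $N$ exists, and
* $(L_x^M,\kappa_i)\equiv_{e_i}(L_y^N,\lambda_i)$.

Let $D_i^M$ and $D_i^N$ be the domain and range of $e_{i+1}$. We identify an ordinal of a model with its set of predecessors, and call a set of ordinals *principal* if it is an ordinal of that model. The tuple is *correct* if $D_i^M=\kappa_{i+1}$ and $D_i^N=\lambda_{i+1}$ for all $i<j$.

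Elements of the models are coded by natural numbers, and $e_0$ is $\Sigma^0_1$. Induction gives the following bounds, uniformly in $M$, $N$ and the tuple.

| Condition | Complexity |
|---|---|
| $e_{i+1}(\xi,\eta)$ | $\Pi^0_{i+1}$ |
| $\xi\in D_i$ | $\Sigma^0_{i+2}$ |
| $D_i=\nu$ | $\Pi^0_{i+3}$ |
| $D_i$ is principal | $\Sigma^0_{i+4}$ |
| a given $j$-tuple is correct | $\Pi^0_{j+2}$ |

**Lemma 5.2.** *Suppose one of $M,N$ is $L_\alpha$ and the other is ill-founded with standard part $\beta<\alpha$. A correct $j$-tuple exists if and only if $\omega_j$ exists in $L_\beta$. It is then unique, with $\kappa_i=\lambda_i=\omega_i^{L_\beta}$. For this tuple, $e_{j+1}$ is the identity on the ordinal $\kappa_j^*$ of Lemma 4.1.*

*Proof.* Assume inductively that $\kappa_j=\lambda_j=\omega_j^{L_\beta}$ and that $e_j$ is the identity on this ordinal.

Two $\kappa_j$-minimal levels related by $\equiv_{e_j}$ are isomorphic, since each is generated by its parameters. One of them is well-founded, so both equal $L_x$ for the same $x<\beta$. Conversely, each $\kappa_j$-minimal $x<\beta$ is matched with itself.

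By Lemma 4.1, $e_{j+1}$ is the identity on $\kappa_j^*$. This set is principal in both models exactly when $\kappa_j^*<\beta$. That completes the induction. ∎

### The last cardinal

For an ordinal $\nu$, define ordinals $d_i(\nu)$ for as long as possible, as follows.

* $d_0(\nu)=\nu+\omega$, provided that $L_{\nu+\omega}\models\nu=\omega_{k+1}$.
* $d_{i+1}(\nu)$ is the least limit ordinal $d>d_i(\nu)$ such that $L_d\models\nu=\omega_{k+1}$ and every tree on $\nu$ in $L_{d_i(\nu)}$ has a branch in $L_\nu$ or a rank function in $L_d$.

This definition can be made inside any model in $\mathcal C$, and it is absolute for standard levels. It has two properties.

**(D1)** *If every $d_i(\nu)$ exists, then $\sup_id_i(\nu)\ge\gamma_{k+4}$.* Indeed, the supremum has the property that defines $\gamma_{k+4}$.

**(D2)** *Each $d_i(\nu)$ is $\nu$-minimal.* This holds for $i=0$. The hull of $\nu+1$ in $L_{d_{i+1}(\nu)}$ contains the definable ordinal $d_i(\nu)$, so by induction it includes $L_{d_i(\nu)}$. The height of its collapse then has the property that defines $d_{i+1}(\nu)$, and so equals $d_{i+1}(\nu)$.

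Now fix a correct $k$-tuple and an ordinal $\lambda$ of $N$ with $D_k^N=\lambda$. Write $e=e_{k+1}$ and $D=D_k^M$. An ordinal $\nu$ of $M$ is a *candidate of index $m$* if

* $\nu\notin D$;
* in $M$, $d_m(\nu)$ exists and $d_{m+1}(\nu)$ does not;
* in $N$, $d_m(\lambda)$ exists; and
* $(L^M_{d_i(\nu)},\nu)\equiv_e(L^N_{d_i(\lambda)},\lambda)$ for all $i\le m$.

This condition is $\Pi^0_{k+2}$. Hence the following statement is $\Pi^0_{k+4}$.

> $(*)$ There is a candidate. For every candidate $\nu$, either there is a candidate of larger index, or both of the following hold:
> (i) $D=\nu$;
> (ii) there are trees $S\in M$ on $\nu$ and $S'\in N$ on $\lambda$ that correspond under $e$, such that $S$ has a branch in $M$ and $S'$ has a rank function in $N$.

Here "correspond" means that $\bar a\in S\iff\bar b\in S'$ whenever $\bar a$ and $\bar b$ are related by $e$. That condition is $\Pi^0_{k+2}$.

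Let $B(M,N)$ be the conjunction of the following two statements.

**(a)** For every $j<k$ and every correct $j$-tuple, if $D_j^N$ is principal, then so is $D_j^M$.

**(b)** For every correct $k$-tuple and every $\lambda$ with $D_k^N=\lambda$, the statement $(*)$ holds.

By the table, $B$ is $\Pi^0_{k+4}$.

**Lemma 5.3.** *Under the hypotheses of Lemma 5.2, if $\alpha<\gamma_{k+4}$, then $B(M,N)$ holds if and only if $M$ is the well-founded model.*

*Proof.* **Case 1: $N=L_\alpha$.** Suppose the largest cardinal of $L_\beta$ is its $\omega_j$ for some $j<k$. Then $D_j=\beta$ is principal in $N$ but not in $M$, so (a) fails.

Otherwise there is a correct $k$-tuple, and $D_k^N$ is an ordinal $\lambda\le\beta$ of $N$. By (D1), only finitely many $d_i(\lambda)$ exist in $N$. So the indices of candidates are bounded. If $(*)$ held, a candidate of largest index would satisfy (i) and (ii). The trees $S$ and $S'$ would then be isomorphic. But $S$ is ill-founded because $M$ is an $\omega$-model, and $S'$ is well-founded because $N$ is well-founded. So (b) fails.

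**Case 2: $M=L_\alpha$.** For a correct $j$-tuple, $D_j^M$ is an ordinal at most $\beta$, so it is principal in $M$. This gives (a). In (b), the assumption that $D_k^N$ is principal implies
$$D=\lambda=\kappa,\qquad\text{where }\kappa=\omega_{k+1}^{L_\beta}<\beta.$$
We verify $(*)$ in three steps.

*Step 1: $\kappa$ is a candidate.* Every limit level between $\kappa+\omega$ and $\beta$ satisfies $\kappa=\omega_{k+1}$. By (D1), there is a largest $\ell$ such that $d_\ell(\kappa)$ exists and is below $\beta$.

Some tree $S^*\in L_{d_\ell(\kappa)}$ on $\kappa$ has neither a branch in $L_\kappa$ nor a rank function in $L_\beta$. Otherwise admissibility would give $d_{\ell+1}(\kappa)<\beta$. By (L2), $S^*$ is ill-founded. So it has no rank function at all, and $d_{\ell+1}(\kappa)$ does not exist in $M$. Both models compute $d_0(\kappa),\dots,d_\ell(\kappa)$ correctly. Hence $\kappa$ is a candidate of index $\ell$.

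*Step 2: every other candidate has index less than $\ell$.* Suppose $\nu>\kappa$ is a candidate of index at least $\ell$. By (D2) and the definition of a candidate, there is an elementary embedding
$$\pi:L_{d_\ell(\kappa)}\to L_{d_\ell(\nu)},\qquad\pi{\restriction}\kappa=\mathrm{id},\quad\pi(\kappa)=\nu.$$
By elementarity, $\pi(S^*)$ has no branch in $L_\nu$. On the other hand, $S^*=\pi(S^*)\cap\kappa^{<\omega}$ belongs to $L_\nu$ by (L1). Since $S^*$ is ill-founded, it has a branch in $L_\nu$ by (L1) and (L2). This is also a branch through $\pi(S^*)$, a contradiction.

*Step 3: $\kappa$ satisfies (i) and (ii).* We already have (i). By (L1), a branch through $S^*$ in $L_\beta$ would be bounded in $\kappa$ and would lie in $L_\kappa$. So there is no such branch.

For each $\xi<\beta$, the set of nodes of $S^*$ of rank less than $\xi$ belongs to $L_\beta$. Suppose no node had rank exactly $\xi$. Then the remaining nodes would form a nonempty tree without leaves, and its leftmost branch would be in $L_\beta$. So every $\xi<\beta$ is the rank of a node.

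By overspill, there is a node $t$ such that $N$ has a rank function for the subtree $S$ of $S^*$ above $t$, and $N$ computes the rank of $S$ to be nonstandard. This tree belongs to $L_\beta$. It is ill-founded, since otherwise (L2) would give it a standard rank in $N$. By (L2) it has a branch in $L_{\beta+1}\subseteq M$. So (ii) holds with $S'=S$. ∎

**Proof of Proposition 5.1.** Write $M\trianglelefteq N$ if $D_0^M$ contains every ordinal of $M$. This relation is $\Pi^0_3$. Put
$$W(M,N)\iff M\trianglelefteq N\ \vee\ \big(\neg(N\trianglelefteq M)\wedge B(M,N)\big).$$
Then $W$ is $\Pi^0_{k+4}$.

Let $M=L_\alpha$. Let $N\in\mathcal C$ be any model other than the countably many well-founded models of height at most $\alpha$. As in Lemma 5.2, $e_1$ matches only ordinals that are standard in both models. So $N\trianglelefteq M$ fails.

If the standard part of $N$ is at least $\alpha$, then $M\trianglelefteq N$ by Lemma 4.1, since every set is countable in $M$. Otherwise $N$ is ill-founded with standard part below $\alpha$. In that case $M\trianglelefteq N$ also fails, and Lemma 5.3 gives $B(M,N)$ and $\neg B(N,M)$.

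In both cases $W(M,N)$ holds and $W(N,M)$ fails. Apply Lemma 3.1. ∎

## 6. The lower bound for $n=3$

The next lemma follows Welch's method [W11, W15] of finding descending sequences by comparing $\Sigma_2$ theories.

**Lemma 6.1.** *Let $N\in\mathcal C$ be ill-founded with standard part $\beta<\gamma_3$. Then $N\oplus\mathrm{Th}(L_\beta)$ computes an infinite descending sequence of ordinals of $N$.*

*Proof.* There is a nonstandard $c_0$ such that every nonstandard limit ordinal $c\le c_0$ satisfies the following.

1. $L_c^N\models$ "every set is countable".
2. There is no standard $\zeta$ with $N\models L_\zeta\prec_{\Sigma_2}L_c$.

For (1), no level below $\beta$ satisfies $\mathsf{ZFC}^-$. So by (L1), every standard limit level satisfies "every set is countable", and overspill applies. If (2) failed for arbitrarily low nonstandard $c$, we would obtain pairs $(\zeta_i,s_i)$ with $s_0>s_1>\cdots$. A subsequence on which $\zeta_i$ is nondecreasing would be an infinite nesting, contrary to $\beta<\gamma_3$.

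Fix a nonstandard limit ordinal $c\le c_0$. We claim that some $\Sigma_2$ sentence is true in $L_c^N$ and false in $L_\beta$.

By Lemma 4.3 inside $N$, the elements on which formulas settle in $L^N_c$ form a level $L_\zeta^N\prec_{\Sigma_2}L_c^N$. By (2), $\zeta$ is nonstandard. So there are formulas $\varphi_0,\varphi_1,\dots$ that settle on a descending sequence of ordinals. For each $i$, the $\Sigma_2$ sentence

> "$\varphi_{i+1}$ settles on a member of the set on which $\varphi_i$ settles"

is true in $L_c^N$. These sentences cannot all be true in the well-founded structure $L_\beta$. This proves the claim.

Using the oracle, search for such a sentence $\exists w\,\psi(w)$, with $\psi$ a $\Pi_1$ formula. No witness in $L_c^N$ belongs to $L_\beta$, because $\Pi_1$ formulas are downward absolute. So the least $d<c$ such that $L_d^N$ contains a witness is nonstandard. The greatest limit ordinal $c'\le d$ is also nonstandard, since $N$ is an $\omega$-model.

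We have computed a nonstandard limit ordinal $c'<c$ from $c$. Iterating gives the descending sequence. ∎

**Proposition 6.2.** *If $L_\alpha$ is good and $\alpha<\gamma_3$, then its theory belongs to $\mathrm{NCR}_3$.*

*Proof.* Let $W(M,N)$ say that the theory of $M$ is a real of $N$, or that $M\oplus N$ computes an infinite descending sequence of ordinals of $N$. This relation is $\Sigma^0_3$.

Let $M=L_\alpha$. Exclude $M$ itself and the countably many $N\in\mathcal C$ whose theories belong to $M$. For every remaining $N$, the relation $W(N,M)$ fails.

Let $\beta$ be the standard part of such an $N$. If $\beta>\alpha$, then the theory of $M$ is a real of $N$. If $\beta\le\alpha$, then $N$ is ill-founded, because the well-founded cases were excluded. In that case $\mathrm{Th}(L_\beta)\le_TM$, so Lemma 6.1 applies. Either way $W(M,N)$ holds. Apply Lemma 3.1. ∎

## 7. The case $n=2$

List the $\Sigma^0_2$ subsets of $\omega^\omega$ as $A_a=\bigcup_jF_{a,j}$, with the $F_{a,j}$ uniformly $\Pi^0_1$. Let $I$ be the set of $a$ such that Player I wins the game with payoff $A_a$. The class $\Gamma=\Game\Sigma^0_2$ of subsets of $\omega$ consists of the sets that are many-one reducible to $I$. By diagonalization, the complement of $I$ is not in $\Gamma$.

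Let $\sigma$ be the least $\Sigma^1_1$-reflecting ordinal. It is an admissible limit of admissible ordinals. We use Solovay's theorem, in the form obtained by combining it with results of Grilliot and Richter–Aczel (see [Mo, 7C] and [A, §2]).

**Theorem 7.1.** *A subset of $\omega$ is in $\Gamma$ if and only if it is $\Sigma_1$-definable over $L_\sigma$, with parameters allowed. If the $\Sigma^0_2$ player wins a $\Sigma^0_2$ game, he has a winning strategy in $L_\sigma$.*

Fix a $\Sigma_1$ definition of $I$ over $L_\sigma$. For $a\in I$, let $|a|$ be the least level containing a witness. Since $I\notin L_\sigma$, these levels are unbounded in $\sigma$, and by admissibility they have order type $\sigma$. The tree of sequences from $I$ with decreasing $|\cdot|$ is in $\Gamma$ and has rank $\sigma$. Adding a root increases the rank, so $\sigma<\gamma_2$ and $I\in L_{\gamma_2}$.

Consider the Kleene–Brouwer order of a well-founded tree in $\Gamma$. Its type is at least the rank of the tree. Its type is also less than $\gamma_2$, since its finite descending sequences form a tree in $\Gamma$. The same holds for sums and products of such orders, so $\gamma_2$ is closed under addition and multiplication.

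In the usual correspondence between $L$ and the jump hierarchy, one step of either hierarchy is simulated by at most $\omega$ steps of the other. This gives two facts.

**(H1)** The result of an arithmetical transfinite recursion from $I$ of length less than $\gamma_2$ belongs to $L_{\gamma_2}$.

**(H2)** Every real in $L_{\gamma_2}$ is computable from the jump hierarchy over $I$ along the Kleene–Brouwer order of some well-founded tree in $\Gamma$.

### The upper bound

We bound the ranks in Wolfe's proof of $\Sigma^0_2$ determinacy. A bound of this kind on strategies is due to Aguilera and Lubarsky [AL].

**Proposition 7.2.** $\mathrm{NCR}_2\subseteq L_{\gamma_2}$.

*Proof.* Write Builder's winning set in $G_2$ as $\{z:\forall j\,\exists m\ Q(j,z{\restriction}m)\}$, where $Q$ is computable and preserved under extending the position. Call a position *safe* if Builder has a winning strategy from it.

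Let $E_j$ be the set of safe positions $q$ that end a round, have length greater than $j$, and satisfy $Q(j,q)$. The complement of $E_j$ is in $\Gamma$, uniformly in $j$.

Let $r_j$ be the usual rank for the game of reaching $E_j$. Thus $r_j(q)=0$ for $q\in E_j$. For other $q$, we have $r_j(q)\le\xi$ if Builder is to move and some successor has rank below $\xi$, or if Challenger is to move and all successors have rank below $\xi$. Positions that receive no ordinal have rank $\infty$.

*Claim: if $p$ is safe, then $r_j(p)<\gamma_2$.*

Computably list the positions extending $p$ as $q_0=p,q_1,\dots$, with each position listed after its predecessors. A string $s\in\omega^m$ prescribes the move $s(i)$ at each $q_i$, $i<m$, at which Challenger is to move. Call $q\supseteq p$ *$s$-reachable* if every $q'$ with $p\subseteq q'\subsetneq q$ is among $q_0,\dots,q_{m-1}$, and $q$ obeys these prescriptions.

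Let $S$ be the tree of those $s$ for which no $s$-reachable $q_i$ with $i<|s|$ lies in $E_j$. Then $S\in\Gamma$. A branch through $S$ would be a strategy for Challenger that avoids $E_j$ from $p$. This is impossible because $p$ is safe. So $S$ is well-founded.

We show by induction on $\xi$ that if $s\in S$ and every $s$-reachable $q_i$ with $i\ge|s|$ has $r_j(q_i)\ge\xi$, then $s$ has rank at least $\xi$ in $S$. Let $\xi'<\xi$ and $m=|s|$.

* If $q_m$ is not $s$-reachable, extend $s$ arbitrarily.
* If $q_m$ is $s$-reachable and Builder is to move, then $q_m\notin E_j$ and all its successors have rank at least $\xi'$. Extend $s$ arbitrarily.
* If $q_m$ is $s$-reachable and Challenger is to move, then $q_m\notin E_j$ and some successor has rank at least $\xi'$. Extend $s$ by that move.

In each case the extension is in $S$ and satisfies the hypothesis for $\xi'$. This completes the induction. Taking $s=\varnothing$ gives $r_j(p)\le\operatorname{rank}(S)<\gamma_2$, and the claim follows.

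The initial position $p_0$ is safe, by Lemma 2.1 and determinacy. From $p_j$, let Builder always make the least move that decreases $r_j$, until a position $p_{j+1}\in E_j$ is reached. This defines a winning strategy $\tau$.

By the claim and (H1), the partial strategy used from any given $p_j$ until $E_j$ is reached belongs to $L_{\gamma_2}$. The target changes only between rounds. So every reply function in Lemma 2.2(2) belongs to $L_{\gamma_2}$. By that lemma, so does every member of $\mathrm{NCR}_2$. ∎

The same construction works in any game won by a player whose winning set is $\Pi^0_2$. The resulting strategy is definable over $L_{\gamma_2}$.

### The lower bound

**Proposition 7.3.** *Every real in $L_{\gamma_2}$ is computable from a member of $\mathrm{NCR}_2$.*

*Proof.* By (H2), it suffices to compute the jump hierarchy over $I$ along a given well-founded tree $S\in\Gamma$. We use a stage comparison game in the style of Moschovakis.

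*The comparison game.* Let $\|x\|_a$ be the least $j$ with $x\in F_{a,j}$, or $\infty$ if there is none. In the game $H(a,b)$, two players build $x,y\in\omega^\omega$. In round $i$, the first plays $x(2i)$, the second plays $y(2i)$, the first plays $y(2i+1)$, and the second plays $x(2i+1)$. The first player wins if $\|x\|_a<\|y\|_b$, which is a $\Sigma^0_2$ condition.

If $a\in I$ and $b\notin I$, the first player wins $H(a,b)$. He combines Player I's winning strategy for $A_a$ with Player II's winning strategy for $A_b$.

First-player strategies for $H(a,b)$ and $H(b,a)$ can be played against each other, with $x$ and $y$ exchanged in the second game. In round $i$ the two strategies first produce $x(2i)$ and $y(2i)$, and then $y(2i+1)$ and $x(2i+1)$.

Suppose the first player wins $H(a,b)$. Then $L_\sigma$ contains a winning strategy, together with a rank function certifying the $\Pi^1_1$ statement that it wins. Let $s_{a,b}$ be the strategy in the $<_L$-least such pair. By Theorem 7.1, there are computable functions $g,c,f$ such that
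$$\begin{aligned}
g(a,b,p,v)\in I&\iff s_{a,b}\text{ exists and }s_{a,b}(p)=v,\\
c(a,b)\in I&\iff a\in I\text{ and }(b\notin I\text{ or }|a|<|b|),\\
f(u)\in I&\iff u\in S.
\end{aligned}$$

*The class.* For $J\subseteq\omega$, let $S_J=\{u:f(u')\in J\text{ for all }u'\subseteq u\}$. Let $\mathcal D$ be the set of triples $(J,t,h)$, with $J\subseteq\omega$, $t:\omega^3\to\omega$ and $h\in\omega^\omega$, that satisfy the following conditions.

1. If $a\in J$ and $b\notin J$, then $c(a,b)\in J$, and for all $p$ and $v$ we have $g(a,b,p,v)\in J\iff v=t(a,b,p)$. For all other pairs $(a,b)$, $t(a,b,\cdot)$ is identically $0$.
2. $h$ codes a jump hierarchy over $J$ along the Kleene–Brouwer order of $S_J$, together with the least witnesses for the $\Pi^0_2$ statement that it is such a hierarchy.

Then $\mathcal D$ is a $\Pi^0_1$ subset of Baire space. It has a unique member $X$ with first coordinate $I$, and $X$ computes the required hierarchy.

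Only countably many members of $\mathcal D$ have $J\subseteq I$. Indeed, the condition on $c$ forces $J=\{a\in I:|a|<\xi\}$ for some $\xi\le\sigma$. The set $J$ determines $t$. It also determines $h$, because $S_J\subseteq S$ is well-founded.

*The tournament.* For $Y=(J,t,h)$ and $Y'=(J',t',h')$, let $W(Y,Y')$ hold in either of the following cases.

* $J\subseteq J'$.
* Both $a=\min(J\setminus J')$ and $b=\min(J'\setminus J)$ exist, and the play $(x,y)$ of $t(a,b,\cdot)$ against $t'(b,a,\cdot)$ satisfies $\|x\|_a<\|y\|_b$.

This relation is $\Sigma^0_2$. Let $Y=(J,t,h)\in\mathcal D$ with $J\not\subseteq I$. If $I\subseteq J$, then $W(X,Y)$ holds and $W(Y,X)$ fails. Otherwise $X$ uses the winning strategy $s_{a,b}$ in the play, so $\|x\|_a<\|y\|_b$. Again $W(X,Y)$ holds and $W(Y,X)$ fails.

*Transfer to Cantor space.* Code $z\in\omega^\omega$ by $0^{z(0)}10^{z(1)}1\cdots$. Fix a computable tree whose set of branches is $\mathcal D$. Let $C$ be the $\Pi^0_1$ class of reals all of whose decoded finite sequences lie on this tree. Then $C$ consists of the codes of members of $\mathcal D$, together with at most countably many reals that have only finitely many 1s.

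On codes, $W$ agrees with a $\Sigma^0_2$ relation on $2^\omega$. By Lemma 3.1, the code of $X$ is in $\mathrm{NCR}_2$. ∎

## 8. Proofs of Theorems A and B

**Proof of Theorem A.** The case $n=1$ is in [RS15]. The case $n=2$ is Propositions 7.2 and 7.3. For $n\ge3$, the inclusion is Proposition 2.4.

For cofinality when $n=3$, apply Lemma 4.2 with $\alpha_0=\gamma_3$, and then Proposition 6.2. When $n\ge4$, let $\alpha_0$ be the $\omega_1$ of $L_{\gamma_n}$. By (L1), $\alpha_0$ is a limit of admissible ordinals and $L_{\alpha_0}$ contains all reals of $L_{\gamma_n}$. Apply Lemma 4.2 and Proposition 5.1. ∎

By Theorems A and C, a winning strategy for the single game $G_n$ computes every real of $L_{\gamma_n}$. It therefore lies outside $L_{\gamma_n}$. On the other hand, every $\Sigma^0_n$ game has a winning strategy in $L_{\gamma_n+1}$. This is classical for $n=1$, follows from §7 for $n=2$, and is Theorem 1.1 for $n\geq3$. This confirms the description of $\gamma_n$ given in the introduction.

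**Proof of Theorem B(2).** Let $n\ge3$ and let $\alpha$ be a limit of admissible ordinals. Then $L_\alpha$ is correct about $\Pi^1_1$ statements.

If $\alpha>\gamma_n$, then $L_\alpha$ satisfies $\Sigma^0_n$ determinacy. It contains a winning strategy $\tau$ for $G_n$ and a list of the reals computable from $\tau$. By Theorem C, this list covers $\mathrm{NCR}_n$.

If $\alpha\le\gamma_n$, then $G_n$ is not determined in $L_\alpha$. Suppose a real $A\in L_\alpha$ coded a list covering $\mathrm{NCR}_n\cap L_\alpha$. By Lemma 4.2 and Propositions 5.1 and 6.2, some $X\in\mathrm{NCR}_n\cap L_\alpha$ computes $A'$. But $X$ is on the list, so $X\le_TA$, a contradiction. ∎

**Proof of Theorem B(1).** The theory $\mathsf{ZFC}^-_k$ proves $\Sigma^0_{k+3}$ determinacy, and second-order arithmetic proves $\Sigma^0_3$ determinacy (Davis and Martin; see [Ma, AK]). Lemmas 2.1 and 2.2 use only arithmetical comprehension. So these theories prove that $\mathrm{NCR}_n$ is countable for $n\le k+3$ and for $n\le3$, respectively.

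For the converse, let $\nu$ be the $\omega_{k+1}$ of $L_{\gamma_{k+4}}$. By (L1), $L_\nu\models\mathsf{ZFC}^-_k$. Since $\nu<\gamma_{k+4}$, the preceding proof shows that $L_\nu\models$ "$\mathrm{NCR}_{k+4}$ is uncountable". The same then holds for every larger $n$. When $k=0$, the reals of $L_\nu$ form a model of second-order arithmetic. ∎

The proof of Theorem B(1) does not depend on Theorem 1.1 or Theorem 7.1.
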